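\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Det}{Det}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\DR}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\TAn}{T^{An}_{(2)}}
\newcommand{\TTop}{T^{Top}_{(2)}}

\title{Analytic and topological $L^2$-torsion of finite volume manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that analytic and topological $L^2$-torsion agree for every non-positively curved locally symmetric space of finite volume and positive fundamental rank, with coefficients in a representation of the ambient Lie group. This answers a question of Wa{\ss}ermann, who treated real hyperbolic manifolds. For unitary coefficients and sofic fundamental group, the equality holds on all $L^2$-acyclic complete oriented manifolds of finite volume and finite homotopy type whose universal cover has bounded geometry. The method also proves the conjectured proportionality of $L^2$-torsion under measure equivalence whenever the coupling is sofic.
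\end{abstract}

\section{Introduction}

Let $G=\R^k\times G_0$, where $G_0$ is a connected linear semisimple Lie group with maximal compact subgroup $K$, and give $X=G/K$ an invariant symmetric metric. Let $\Gamma<G$ be a torsion-free lattice and $M=\Gamma\backslash X$. Every non-positively curved locally symmetric manifold of finite volume is finitely covered by one of this form \cite{Eb}. The \emph{fundamental rank} of $G$ is $\delta(G)=k+\rk_{\mathbb C}G_0-\rk_{\mathbb C}K$.

Let $\rho$ be a finite direct sum of irreducible, unimodular, finite-dimensional complex representations of $G$. For $k=0$, every finite-dimensional representation qualifies. The associated flat bundle over $X$ carries the homogeneous metric of \cite{MM}, and its heat kernels define the analytic $L^2$-torsion $\TAn(M,\rho)$. By homogeneity, $\log\TAn(M,\rho)=\Vol(M)\,t_X(\rho)$ with $t_X(\rho)$ independent of $\Gamma$.

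The topological $L^2$-torsion $\TTop(M,\rho)$ is read off from a finite CW-model of $M$. It exists only if the twisted cellular complex is $L^2$-acyclic and of determinant class. For $\delta(G)=0$ the first condition fails, because $\chi(M)\neq0$. Our main result covers all remaining cases.

\begin{THM}\label{A}
If $\delta(G)>0$, then $(M,\rho)$ is topologically $L^2$-acyclic, its topological Novikov--Shubin invariants are positive, and
\[\TTop(M,\rho)=\TAn(M,\rho).\]
\end{THM}

For closed manifolds, the equality is due to Burghelea, Friedlander, Kappeler and McDonald \cite{BFKM} for unitary coefficients and to Zhang \cite{Zh} for unimodular ones. L\"uck and Schick \cite{LS} proved it for cusped real hyperbolic manifolds with trivial coefficients. Wa{\ss}ermann \cite{Wa} extended their result to representations of $\mathrm{SO}_0(n,1)$, and asked whether $\TTop(M,\rho)$ can be defined, and equals $\TAn(M,\rho)$, for all non-positively curved locally symmetric spaces. Theorem \ref{A} answers this question. In higher rank, the closest earlier result we know is Kammeyer's \cite{Ka}: the untwisted $\log\TTop$ of a non-uniform lattice vanishes when $\delta(G)$ is positive and even.

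The numbers $t_X(\rho)$ are computed in \cite{Ol,BV,MP}. For semisimple $G$ with $\delta(G)>0$ it follows that the untwisted $\log\TTop$ is non-zero exactly when $\delta(G)=1$. For torsion-free subgroups of finite index in $\mathrm{SL}_n(\Z)$, it is thus non-zero if $n=3,4$ and zero if $n\geq5$. In higher rank, representations which do not extend to $G$ can be treated as well (Corollary \ref{allreps}).

Local symmetry is not essential. Call a smooth function $r$ on a Riemannian manifold a \emph{depth function} if it is proper and bounded below, all its derivatives of positive order are bounded, and $|\nabla r|$ is bounded away from zero on $\{r\geq-1\}$.

\begin{THM}\label{B}
Let $M$ be a complete, connected, oriented Riemannian manifold of finite volume and finite homotopy type whose universal cover has bounded geometry. Let $\rho$ be a finite-dimensional representation of $\Gamma=\pi_1(M)$. Assume one of the following.
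\begin{enumerate}
\item[(i)] $\Gamma$ is sofic, $\rho$ is unitary, and the flat bundle has its flat metric.
\item[(ii)] $M$ has a depth function, $\Wh(\Gamma)=0$, and the flat bundle has a unimodular metric of bounded geometry.
\end{enumerate}
Then the de Rham complex is $L^2$-acyclic and of determinant class if and only if the cellular complex is, and in that case $\TTop(M,\rho)=\TAn(M,\rho)$. Under (i), $L^2$-acyclicity implies determinant class.
\end{THM}

Case (i) imposes no further condition on the ends. It is the torsion analogue of the Cheeger--Gromov theorem on $L^2$-Betti numbers \cite{CG}. The tool behind it also applies to measure equivalence. A \emph{coupling} of countable groups $\Gamma$ and $\Lambda$ is a standard measure space $(\Sigma,m)$ with commuting measure preserving actions, each having a fundamental domain of finite positive measure. Its \emph{index} is $c=m(\Sigma/\Gamma)/m(\Sigma/\Lambda)$.

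\begin{THM}\label{C}
Let $\Gamma$ and $\Lambda$ be $L^2$-acyclic groups with finite classifying spaces, and let $\Sigma$ be a coupling of index $c$. If the action of $\Gamma$ on $\Sigma/\Lambda$ is essentially free and sofic in the sense of \cite{EL}, then
\[\log\TTop(B\Gamma)=c\cdot\log\TTop(B\Lambda).\]
\end{THM}

L\"uck, Sauer and Wegner conjectured this formula for all couplings \cite[Conjecture 1.2]{LSW}. They proved it for uniform couplings, assuming a measure-theoretic form of the determinant conjecture. Theorem \ref{C} needs no uniformity or integrability. We do not prove the conjecture for non-sofic couplings, nor Theorem \ref{B} without (i) or (ii). Note that a counterexample to the determinant conjecture for general groups has been announced \cite{OAI}.

The proofs in \cite{LS,Wa} truncate the cusps and estimate small eigenvalues uniformly. We instead compare both torsions with a third one, that of the nerve of an invariant random net in $X$. This nerve has bounded degree however thin the cusps are; the framework is Gaboriau's \cite{Ga}. The comparison with $\TTop$ is made in two ways. One uses the maximum principle for Fuglede--Kadison determinants. The other writes the torsion as an alternating sum of entropies of approximate circle-valued cocycles, in the spirit of the entropy formulas for algebraic actions in \cite{LT,Ha}. Neither relies on the determinant approximation conjecture, which is false \cite{Ka26}.

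Section \ref{prelim} fixes notation and Section \ref{known} collects known results. In Section \ref{nets} we introduce nets, state three comparison theorems and deduce Theorems \ref{A}--\ref{C} from them. The last three sections prove the comparison theorems. Of these, Theorem \ref{A} needs only Section \ref{depth}.

\section{Preliminaries}\label{prelim}

\subsection{Hilbert cochain complexes}
A \emph{complex} is a cochain complex of finite length, with bounded differentials, of finite-dimensional Hilbert modules over a finite von Neumann algebra with a trace. We use the theory of \cite[Chapters 1--3]{Lu}, which applies to any such algebra. Let $F_p(C,\lambda)$ be the spectral density function of $d^p$ on $(\im d^{p-1})^\perp$. For $C$ of determinant class put
\[\tau(C)=\sum_p(-1)^p\log\det d^p .\]
We call $C$ \emph{admissible} if it is $L^2$-acyclic and of determinant class, and \emph{null} if moreover $\tau(C)=0$. Contractions and homotopies of complexes are bounded. The first two facts below are contained in \cite[Theorem 3.35]{Lu}, and the third is due to Gromov and Shubin \cite{GS}.

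\begin{enumerate}
\item[(H1)] Let $C'\subset C$ be a closed subcomplex. If two of $C'$, $C$, $C/C'$ are admissible, then so is the third, and $\tau(C)=\tau(C')+\tau(C/C')$.
\item[(H2)] If $f\colon C\to C'$ is a homotopy equivalence of determinant class complexes with null cone, then $\tau(C)=\tau(C')-\sum_p(-1)^p\log\det H^p(f)$. An isomorphism of determinant one in each degree has null cone.
\item[(H3)] Let $f\colon C\to C'$ and $g\colon C'\to C$ be cochain maps with $1-gf=d\kappa+\kappa d$, where $f,g,\kappa$ have norm at most $L$. Then $F_p(C,\lambda)\leq F_p(C',2L^2\lambda)$ for $\lambda\leq1/(2L)$.
\end{enumerate}

To check the constants in (H3), let $\pi$ be the projection orthogonal to the coboundaries. If $x=\pi x$ and $\|dx\|\leq\lambda\|x\|$, then $x=\pi g\pi fx+\pi\kappa dx$ gives $\|x\|\leq2L\|\pi fx\|$. Hence $\|d\pi fx\|\leq2L^2\lambda\|\pi fx\|$.

\subsection{The two torsions}
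From now on $X$ is a complete Riemannian manifold of \emph{bounded geometry}: its injectivity radius is positive and all derivatives of its curvature are bounded. The group $\Gamma$ acts freely, properly and isometrically, and $M=\Gamma\backslash X$ has finite volume. Given $\rho\colon\Gamma\to\mathrm{GL}(V)$, a metric on the flat bundle is an equivariant family $(h_x)_{x\in X}$ of Hermitian forms on $V$. We assume that it is \emph{unimodular}, meaning that all $h_x$ have the same volume form, and of \emph{bounded geometry}, meaning that $h^{-1}dh$ and all its derivatives are bounded. In particular $h_x\leq e^{C d(x,y)}h_y$.

Let $\DR=\DR(X)$ be the $L^2$-de Rham complex with values in $V$, and $\DR_1$ its spectral subcomplex for $\Delta\leq1$. We call $\DR$ admissible if $\DR_1$ is. Traces are integrals over $M$ of traces of kernels on the diagonal. Put
\begin{equation}\label{tauT}
\Theta(t)=\frac12\sum_p(-1)^pp\,\tr e^{-t\Delta_p},\qquad
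\tau_T=\frac{d}{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^Tt^{s-1}\Theta(t)\,dt .
\end{equation}
In the admissible case, $\log\TAn(M,\rho)=\tau(\DR)=\lim_{T\to\infty}\tau_T$. If $\DR$ is only of determinant class, one first removes the kernels of the $\Delta_p$. For a bounded complex $C$, the same recipe returns $\tau(C)$.

For a finite free $\Gamma$-CW complex $Z$, let $C(Z)$ be the complex of $\ell^2$-cochains with values in $V$. Here the cells carry an equivariant family of Hermitian forms with the given volume form. If $Z$ is $\Gamma$-homotopy equivalent to the universal cover of $M$ and $C(Z)$ is admissible, then $\log\TTop(M,\rho)=\tau(C(Z))$. Independence of $Z$ follows from:

\begin{enumerate}
\item[(W)] If $\Wh(\Gamma)=0$, or if $\Gamma$ is sofic and $\rho$ is trivial, then every contractible finite based free $\Z\Gamma$-complex gives rise to a null complex.
\end{enumerate}

In the first case this follows from unimodularity. In the second it follows from the determinant conjecture for sofic groups \cite{ES}. The Whitehead group of a torsion-free discrete subgroup of $\mathrm{GL}_m(\R)$ vanishes \cite{FJ}.

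\subsection{Random complexes}
Let $\Gamma$ act on a standard probability space $(\Omega,\mu)$, preserving $\mu$. A \emph{random $\Gamma$-set} is an equivariant Borel family $(S_\omega)_{\omega\in\Omega}$ of countable sets such that $\Gamma$ acts freely on the total space with a Borel fundamental domain. The measure of this domain, for $\mu$ times counting measure, is the \emph{intensity}. A \emph{random complex} is an equivariant Borel family $N=(N_\omega)$ of simplicial complexes whose simplices form a random $\Gamma$-set. It is \emph{bounded} if it has finite intensity and uniformly bounded vertex degrees.

In that case the $\ell^2$-cochains of the fibres form a complex $C(N)$ over $L^\infty(\Omega)\rtimes\Gamma$. Morphisms are bounded equivariant fields of operators, and the trace integrates the diagonal over a fundamental domain. Relative complexes $C(N,N')$ are defined in the same way. We identify $Z$ with $\Omega\times Z$, which has the same spectral invariants.

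Two random complexes are \emph{measurably equivalent} if their integral chain complexes are chain homotopy equivalent through equivariant Borel families of maps and homotopies. No bounds are required. This holds if all fibres of both are contractible, or if one is a subcomplex of the other and the inclusion is a homotopy equivalence in each fibre. Indeed, the usual induction over simplices can be carried out on a fundamental domain, always taking the first solution in a Borel enumeration of the integral chains. We make all such choices in this way.

\section{Known comparison results}\label{known}

\begin{theorem}[{\cite{BFKM}, \cite[Theorem 3.149]{Lu}, \cite{Zh}}]\label{closed}
Let $M$ be closed and oriented, and let $Z$ be the lift to $X$ of a smooth triangulation. Integration $I\colon\DR_1\to C(Z)$ is a homotopy equivalence. If the complexes are of determinant class, then
\[\tau(\DR)=\tau(C(Z))-\sum_p(-1)^p\log\det H^p(I).\]
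\end{theorem}

Zhang works with a Thom--Smale complex, which is simple homotopy equivalent to $Z$. His anomaly term vanishes because $h$ is unimodular.

\begin{lemma}[Induction]\label{ind}
Let $\Sigma$ be a coupling of index $c$ and $Z$ a finite free simplicial $\Lambda$-complex. Then $\Sigma\times_\Lambda Z$ is a bounded random $\Gamma$-complex over $\Sigma/\Lambda$, and the spectral measures of its Laplacians are $c$ times those of $Z$. If $\Sigma=G$ and $\Gamma,\Lambda$ are lattices, this also holds with coefficients in a representation of $G$, using the translated Hermitian forms.
\end{lemma}
\begin{proof}
Each fibre is isometric to $Z$, coefficients included. So a polynomial in the Laplacian has the same diagonal trace at $[s,\sigma]$ as at $\sigma$. A fundamental domain for $\Gamma$ is the product of a $\Gamma$-fundamental domain in $\Sigma$ with representatives for the $\Lambda$-orbits of simplices.
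\end{proof}

\begin{lemma}\label{planch}
In the setting of Theorem \ref{A}, $F_p(\DR_1,\lambda)=O(\lambda^{\delta(G)})$ as $\lambda\to0$.
\end{lemma}
\begin{proof}
We may take $\rho$ irreducible. Let $k=0$ first. By Kuga's lemma and Harish-Chandra's Plancherel theorem, the spectral measure of $\Delta_p$ is a finite sum of push-forwards of measures $q(\nu)\,d\nu$ under maps $\nu\mapsto|\nu|^2+b$ (see \cite{Ol,MP}). Here $q$ is analytic and $\nu$ ranges over the dual of the split component of a cuspidal parabolic subalgebra, which has dimension at least $\delta(G)$. Since $\Delta_p\geq0$, we have $b\geq0$, and the claim follows. The factor $\R^k$ acts by a unitary character and contributes a further factor $O(\lambda^k)$.
\end{proof}

\section{Nets, depth functions and the main theorems}\label{nets}

\subsection{The nerve of a net}
Fix $\eps>0$, sufficiently small for the geometric bounds at hand, and let $U\subset X$ be open and invariant. A \emph{net for $U$} is a random $\Gamma$-set $P$ with an equivariant Borel map to $X$ such that the $\eps/2$-balls around the points of $P_\omega$ cover $U$, and the number of points of $P_\omega$ in a unit ball is uniformly bounded. A net for $X$ is simply called a net. Averaging over unit balls shows that the points of $P$ in an invariant set $A$ have intensity at most a constant times the volume, in $M$, of the $1$-neighbourhood of $A$. In particular $P$ has finite intensity.

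If $\Gamma\backslash U$ is relatively compact, finitely many orbits form a \emph{deterministic} net for $U$. If $\Gamma$ acts freely on $\Omega$, nets for $X$ exist, with a bound depending only on $\eps$ and the geometry. To see this, take a locally finite invariant $\eps/4$-dense set $Q\subset X$. Join $[\omega,x]$ and $[\omega,y]$ in $\Gamma\backslash(\Omega\times Q)$ when $0<d(x,y)<\eps/4$. This locally finite Borel graph has no loops, so it has a Borel maximal independent set \cite{KST}, which defines a net.

Let $N(P,U)$ be the nerve of the cover of $U$ by the sets $U\cap B(x,\eps)$, $x\in P_\omega$, and put $N(P)=N(P,X)$. The vertices of a simplex $\sigma$ have a centre of mass $x_\sigma$. Hence $\Gamma$ acts freely on simplices, and $N(P,U)$ is a bounded random complex. We give $\sigma$ the form $h_{x_\sigma}$. Call $U$ \emph{good} if every non-empty intersection of $U$ with one or more (finitely many) $\eps$-balls is contractible. Small balls are convex, so $X$ is good.

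\begin{lemma}\label{change}
If $U$ is good and $P\subset P'$ are nets for $U$, then $C(N(P',U),N(P,U))$ is contractible and null.
\end{lemma}
\begin{proof}
Filter by the number of vertices in $P'\setminus P$. The associated graded complex is the orthogonal sum, over simplices $\sigma$ with all vertices in $P'\setminus P$, of shifted augmented complexes $\widetilde C^*(L_\sigma)\otimes V$. Here $L_\sigma$ is the nerve of the cover of $U\cap\bigcap_{x\in\sigma}B(x,\eps)$ by the balls of $P$. By the nerve theorem $L_\sigma$ is contractible. Only finitely many isomorphism types occur, so there are uniformly bounded contractions. By (H2) we may use the single form $h_{x_\sigma}$ throughout the summand of $\sigma$. A finite acyclic based complex over $\Z$ has torsion zero, so the graded complex is null. The filtration is finite, and (H1) finishes the proof.
\end{proof}

\subsection{A depth function on locally symmetric spaces}
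The following construction is a uniform version of the Morse functions on thin parts used by Gromov and by Gelander \cite{Ge}.

\begin{proposition}\label{depthfn}
Every $M$ as in Theorem \ref{A} has a depth function $r$ with $\Vol\{r>R\}\leq Ce^{-cR}$ for some $C,c>0$.
\end{proposition}
\begin{proof}
The image of $\Gamma$ in the isometry group of $G_0/K$ is a lattice, and $M$ maps properly onto the resulting orbifold, with tori of a fixed volume as generic fibres \cite{Eb}. We may therefore assume that $G$ is semisimple, adjoint and without compact factors, provided we allow torsion in $\Gamma$.

First, an element of $\Gamma$ which is conjugate into a sufficiently small identity neighbourhood is unipotent. Its eigenvalues under $\Ad$ are close to $1$, so it suffices to show this for a bounded power. We may thus pass to a subgroup of finite index and then to a torsion-free irreducible factor. In a uniform lattice the element is trivial. In rank one, the lengths of closed geodesics are bounded below, and the finitely many cusp groups are virtually unipotent. A non-uniform irreducible lattice of higher rank virtually preserves a $\Z$-lattice in $\mathfrak g$, by arithmeticity \cite{Ma}. The characteristic polynomial is then integral and close to $(T-1)^{\dim G}$, hence equal to it.

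For $x=gK$ and $Y\in\mathfrak g$ put $|Y|_x=|\Ad(g)^{-1}Y|$, using the norm given by the Cartan involution. Let $\mathcal Y=\{Y\neq0:\exp Y\in\Gamma\}$. For small $\eps_0$, the elements of $\mathcal Y$ with $|Y|_x\leq\eps_0$ generate a nilpotent Lie algebra \cite[Theorem 8.16]{Ra}. They are nilpotent by the previous paragraph, so by Lie's theorem the whole algebra consists of nilpotent elements. It therefore lies in the nilradical of a minimal parabolic subalgebra. The corresponding root space decomposition at $x$ is orthogonal. A fixed regular direction in the Weyl chamber thus gives a unit vector $H\in T_xX$ with
\begin{equation}\label{contract}
H(\log|Y|)\leq-a\qquad\text{for all }Y\in\mathcal Y\text{ with }|Y|_x\leq\eps_0,
\end{equation}
where $a>0$ is independent of $x$.

Let $s=\dim G$, and let $\chi$ be smooth and non-increasing, equal to $1$ on $[0,\eps_0/2]$ and to $0$ on $[\eps_0,\infty)$. Define invariant functions
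\[u(x)=\sum_{Y\in\mathcal Y}\chi(|Y|_x)\,|Y|_x^{-s},\qquad r=\log(1+u)-2 .\]
By \eqref{contract}, $Hu\geq sa\,u$. Hence $|\nabla r|\geq sa/2$ on $\{r\geq-1\}$.

Let $m(x)$ be the minimum of $\eps_0/2$ and all $|Y|_x$, $Y\in\mathcal Y$. The $Y$ with $|Y|_x\leq\eps_0$ are separated by a fixed multiple of $m(x)$. Their number is therefore at most $Cm^{-s}\leq C'(1+u)$. By homogeneity, the derivatives of $\log|Y|_x$ are bounded uniformly in $Y$. It follows that $|\nabla^ju|\leq C_j(1+u)$, so all derivatives of $r$ are bounded.

Since the volume is finite, $m\to0$ at infinity, and $r$ is proper. Finally, $u\leq Cm^{-2s}$, and $\Vol\{m<t\}=O(t^{c'})$ for some $c'>0$ by \cite[Theorem 1.2]{GLM}.
\end{proof}

\subsection{Three comparison theorems}
In the first and third theorem, $X$ is the universal cover of $M$ and $Z$ is a finite model for it.

\begin{theorem}\label{T1}
Suppose that $M$ has a depth function $r$ and that $\Wh(\Gamma)=0$. Let $P$ be a net. Then $C(N(P))$ is admissible if and only if $C(Z)$ is, and then $\tau(C(N(P)))=\log\TTop(M,\rho)$. If $\Vol\{r>R\}$ decays exponentially and $F_p(C(N(P)),\lambda)=O(\lambda^a)$ with $a>0$, then $F_p(C(Z),\lambda)=O(\lambda^{a'})$ for some $a'>0$.
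\end{theorem}

\begin{theorem}\label{T2}
Let $\Gamma\curvearrowright\Omega$ be essentially free and sofic, and use trivial coefficients. Let $N$ and $N'$ be measurably equivalent bounded random complexes. If $C(N)$ is $L^2$-acyclic, then $C(N)$ and $C(N')$ are admissible and have the same torsion.
\end{theorem}

\begin{theorem}\label{T3}
Assume (i) of Theorem \ref{B} with $\rho$ trivial, or (ii). Let $P$ be a net over an essentially free action. Then $C(N(P))$ is admissible if and only if $\DR$ is, and then $\tau(C(N(P)))=\log\TAn(M,\rho)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{A}]
By Borel's theorem and Selberg's lemma, $G$ has a torsion-free uniform lattice $\Lambda$. Let $P_0$ be a deterministic $\Lambda$-net. Its nerve is a finite model for $\Lambda\backslash X$. By Lemma \ref{planch}, Theorem \ref{closed} and (H3), the spectral density functions of $C(N(P_0))$ are $O(\lambda^{\delta(G)})$. By Theorem \ref{closed} and (W), its torsion is $\Vol(\Lambda\backslash X)\,t_X(\rho)$.

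The translates $gP_0$, for $g\Lambda\in G/\Lambda$, form a net $P$ for the action of $\Gamma$, and $N(P)=G\times_\Lambda N(P_0)$. By Lemma \ref{ind}, $C(N(P))$ satisfies the same spectral estimate and has torsion $\Vol(M)\,t_X(\rho)$. Now apply Proposition \ref{depthfn} and Theorem \ref{T1}.
\end{proof}

\begin{corollary}\label{allreps}
Let $G$ be the group of real points of a simply connected semisimple algebraic group, without compact factors, of real rank at least two and with $\delta(G)>0$. Let $\Gamma$ be a torsion-free irreducible lattice. For every finite-dimensional complex representation $\pi$ of $\Gamma$, the torsion $\TTop(M,\pi)$ is defined. It equals $\TAn(M,\rho)$, where $\rho$ is the continuous part of $\pi$ given by superrigidity.
\end{corollary}
\begin{proof}
The abelianization of $\Gamma$ is finite, so $\pi$ is unimodular. On a subgroup of finite index, $\pi(\gamma)=\rho(\gamma)\kappa(\gamma)$, where $\rho$ is a representation of $G$ and $\kappa$ takes values in a compact group centralizing $\rho(G)$ \cite{Ma}. Average $h$ over that group. The cochain complexes for $\pi$ and $\rho$ then have the same Laplacians, with the same diagonal traces. Apply Theorem \ref{A} and multiplicativity under finite covers.
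\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $P$ be a net over a Bernoulli shift with atomless base. Case (ii) follows from Theorems \ref{T1} and \ref{T3}. In case (i), $h$ is constant, so all spectral measures are $\dim V$ times the untwisted ones. We may thus take $\rho$ trivial. The Bernoulli shift is sofic \cite{EL}. Let $Q\subset X$ be invariant, locally finite and $\eps/2$-dense. By the nerve theorem, the inclusions $N(P),N(Q)\subset N(P\sqcup Q)$ are fibrewise homotopy equivalences, and $N(Q)$ is $\Gamma$-homotopy equivalent to a finite simplicial model $Z$. So $N(P)$ and $Z$ are measurably equivalent, and Theorems \ref{T2} and \ref{T3} apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Choose finite simplicial classifying spaces. The random complexes $(\Sigma/\Lambda)\times E\Gamma$ and $\Sigma\times_\Lambda E\Lambda$ have contractible fibres, so they are measurably equivalent. Apply Theorem \ref{T2} and Lemma \ref{ind}.
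\end{proof}

\section{The depth filtration}\label{depth}

The next lemma lets us add up infinitely many null complexes, with no assumption on how fast their dimensions decay.

\begin{lemma}\label{triang}
Let $C=C_0\supset C_1\supset\cdots$ be closed subcomplexes with $\dim C_j\to0$. Suppose that the quotients $C_j/C_{j+1}$ are null and have contractions $\kappa_j$ with $\sup_j\|\kappa_j\|<\infty$. Then $C$ is null.
\end{lemma}
\begin{proof}
Identify $C$ with the orthogonal sum of the quotients, and put $\kappa=\bigoplus\kappa_j$. Then $U=d\kappa+\kappa d$ has the form $1+A$ with $AC_j\subset C_{j+1}$. Write $\Det$ for the Fuglede--Kadison determinant, taken to be zero on non-injective operators. By Brown \cite{Br}, $\Det$ is multiplicative over the diagonal blocks of a finite block triangular operator, and $v(z)=\log\Det(1+zA)$ is subharmonic on $\mathbb C$. For every $j$,
\[v(z)=\log\Det\big((1+zA)|_{C_j}\big)\leq\dim C_j\cdot\log(1+|z|\,\|A\|).\]
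Thus $v\leq0=v(0)$. The maximum principle gives $v\equiv0$, so $\Det U=1$.

The operator $U$ preserves each $\ker d^p$. Its determinant on $\ker d^p$ is therefore at least $\max(1,\|U\|)^{-\dim C}$. In particular it is a weak automorphism of $\ker d^p$. On this subspace $U=d^{p-1}\kappa$, so $C$ is $L^2$-acyclic. Composing $\kappa$ with the projection onto $(\ker d^{p-1})^\perp$ writes $U|_{\ker d^p}$ as a product of two weak isomorphisms. This yields
\[\det d^{p-1}\geq\big(\max(1,\|U\|)\max(1,\|\kappa\|)\big)^{-\dim C}.\]
Also $\det d^{p-1}\leq\max(1,\|d\|)^{\dim C}$. So $C$ is admissible and $|\tau(C)|\leq b\dim C$, where $b$ depends only on the length of $C$ and on bounds for $\|d\|$ and $\|\kappa\|$.

The same holds for each $C_j$, with the same $b$. By (H1), $\tau(C)=\tau(C_j)$ for all $j$. Let $j\to\infty$.
\end{proof}

Now assume the hypotheses of Theorem \ref{T1}, and put $X_R=\{r<R\}\subset X$. For $R\geq0$, the gradient flow shows that $X_R\subset X$ is a $\Gamma$-homotopy equivalence.

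\begin{lemma}\label{good}
If $\eps$ is small, then $X_R$ is good for all $R\geq0$.
\end{lemma}
\begin{proof}
Let $x$ lie in $X_R$ and in finitely many $\eps$-balls. If $B(x,2\eps)\subset X_R$, the intersection is geodesically convex. Otherwise $r(x)\geq-1$. Then $r$, together with the normal coordinates at $x$ orthogonal to $\nabla r(x)$, is a chart on a ball of fixed radius. In this chart the metric, its inverse and the Christoffel symbols are uniformly bounded. The Euclidean Hessian of $d(y,\cdot)^2$ thus differs from the Riemannian one by $O(d(y,\cdot))$. It is therefore positive on a small Euclidean ball containing all our $\eps$-balls. These are consequently convex in the chart, and $X_R$ is a half-space there.
\end{proof}

Write $N_j(P)=N(P,X_j)$ for $j=0,1,2,\dots$, and abbreviate $N_j=N_j(P)$ and $N=N(P)$.

\begin{lemma}\label{steps}
The complexes $C(N_{j+1},N_j)$ are null and have contractions bounded independently of $j$.
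\end{lemma}
\begin{proof}
Cut off the vector field $-\nabla r/|\nabla r|^2$ on $\{r<-1/2\}$ so that it vanishes on $\{r\leq-1\}$. In time one, its flow pushes $X_{j+1}$ into $X_j$, preserves both sets, and moves points by at most a constant $b$.

Let $N_j[x,a]$ be the full subcomplex of $N_j$ on the vertices in $B(x,a)$. The union of the $\eps$-balls around these vertices lies between $B(x,a-\eps)$ and $B(x,a+\eps)$. By Lemma \ref{good} and naturality of the nerve theorem, the inclusion
\[(N_{j+1}[x,a],N_j[x,a])\subset(N_{j+1}[x,a'],N_j[x,a']),\qquad a'=a+b+2\eps,\]
induces zero on integral homology.

We construct a contraction $\kappa$ of the relative integral chains by induction on dimension. The chain $\sigma-\kappa\partial\sigma$ is a relative cycle with bounded coefficients, supported within bounded distance of $\sigma$. It therefore bounds within a slightly larger distance. Up to isomorphism only finitely many such configurations occur, over all $j$, $\omega$ and $\sigma$. So the filling $\kappa\sigma$ can be chosen with bounded coefficients. The transpose of $\kappa$ has bounded entries and bounded propagation, hence is uniformly bounded on $V$-valued $\ell^2$-cochains.

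To compute the torsion, take a deterministic net $Q$ for $X_{j+1}$ and put $P'=P\sqcup Q$. Then $(N_{j+1}(Q),N_j(Q))$ is a pair of finite free $\Gamma$-complexes whose inclusion is a homotopy equivalence. Its complex is null by (W). Lemma \ref{change} and (H1) show successively that the pairs
\[(N_{j+1}(P'),N_j(Q)),\quad(N_{j+1}(P'),N_j(P')),\quad(N_{j+1}(P'),N_j(P)),\quad(N_{j+1}(P),N_j(P))\]
have null complexes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Filter $C(N,N_0)$ by the subcomplexes $C(N,N_j)$. Their dimensions tend to zero, since $N=\bigcup N_j$ has finite intensity. By Lemmas \ref{triang} and \ref{steps}, $C(N,N_0)$ is null. Let $Q$ be a deterministic net for $X_0$. Then $N_0(Q)$ is a finite model for $X$, which by (W) we may take as $Z$. Lemma \ref{change} compares both $N_0$ and $Z$ with $N_0(P\sqcup Q)$. The first assertion now follows from (H1). Moreover, $C(N_0)$ and $C(Z)$ are homotopy equivalent.

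For the second assertion, form $U=1+A$ as in Lemma \ref{triang} on the complex $C(N_j,N_0)$, where $j\geq1$. There $A^j=0$, so $\kappa U^{-1}$ is a contraction whose norm grows at most exponentially in $j$. Hence the restriction $C(N_j)\to C(N_0)$ is a homotopy equivalence with inverse and homotopies of at most exponential norm. By (H3) there is $b$ with
\[F_p(C(N_0),\lambda)\leq F_p(C(N_j),e^{bj}\lambda)\qquad\text{for }\lambda\leq e^{-bj}.\]
The differential of $C(N_j)$, extended by zero, differs from that of $C(N)$ by an operator of rank at most $2\dim C(N,N_j)$. The simplices of $N\setminus N_j$ lie within distance $\eps$ of $\{r\geq j\}$, so this rank is $O(e^{-cj})$. Therefore
\[F_p(C(N_0),\lambda)\leq C(e^{bj}\lambda)^a+Ce^{-cj}.\]
Take $j=\lfloor\log(1/\lambda)/2b\rfloor$, and pass from $N_0$ to $Z$ by (H3).
\end{proof}

\section{Torsion as an entropy}\label{entropy}

\subsection{Finite models}
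Assume the hypotheses of Theorem \ref{T2}. Let $S$ be the set of simplices of $N\sqcup N'$ modulo $\Gamma$, with its measure rescaled to have mass one. Let $\mathcal R$ be the equivalence relation on $S$ of lying in a common fibre. It is a restriction of an amplification of the orbit relation, and hence sofic.

The differentials belong to the ring $\Z\mathcal R$ of bounded Borel matrices $\mathcal R\to\Z$ with boundedly many non-zero entries in each row and column. Each element of this ring is a finite integral combination of Borel partial bijections. Soficity therefore provides a sequence of integers $n\to\infty$, and matrices $a_n\in M_n(\Z)$ for $a\in\Z\mathcal R$, with the following properties.
\begin{itemize}
\item For each $a$, the norms of the $a_n$ are bounded, and $\frac1n\tr a_n\to\tr a$.
\item The map $a\mapsto a_n$ respects sums, products and adjoints up to matrices with $o(n)$ non-zero entries.
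\item Indicator functions of subsets of $S$ go to diagonal projections.
\end{itemize}
We obtain matrices $d_n^p\colon\Z^{m_p}\to\Z^{m_{p+1}}$ modelling $C(N)$, with $\sum m_p\leq n$, and likewise $d'_n$ for $N'$. Replacing $o(n)$ rows by zero, one degree after another, we arrange that $d_n^2=0$ and $(d'_n)^2=0$. The spectral measures of these finite complexes, divided by $n$, converge weakly to those of $C(N)$ and $C(N')$.

Let $\T=\R/\Z$. The map $d_n^p$ descends to the flat torus $T_p=\T^{m_p}/d_n\T^{m_{p-1}}$. On each torus in this section, put $|x|=n^{-1/2}\operatorname{dist}(x,0)$. A \emph{$\beta$-cocycle} is a point $x$ with $|d_nx|\leq\beta$. Fix a free ultrafilter, and write $\lim_n$ for the limit along it. Define
\[S_p(\alpha,\beta)=\lim_n\frac1n\log\max|E|,\qquad e_p(N)=\sup_{\alpha>0}\inf_{\beta>0}S_p(\alpha,\beta),\]
where $E\subset T_p$ runs over the sets of $\beta$-cocycles with $|x-y|>\alpha$ for all distinct $x,y\in E$.

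\subsection{Invariance of the entropies}

\begin{lemma}\label{inv}
The complex $C(N')$ is $L^2$-acyclic, and $e_p(N)=e_p(N')$ for all $p$.
\end{lemma}
\begin{proof}
Transposing the measurable equivalence gives cochain maps $f$ from $N$ to $N'$ and $g$ back, with $gf-1=d\kappa+\kappa d$, and similarly for $fg$. They are Borel matrices over $\mathcal R$ with finitely many non-zero entries in each row. Measure the size of such a matrix by the measure of its set of non-zero rows. Multiplication is continuous for this size. Moreover $\Z\mathcal R$ is dense, because $\mathcal R$ is a countable union of graphs of partial bijections. In particular these matrices define affiliated operators. The two complexes are thus homotopy equivalent over the algebra of affiliated operators, and have the same $L^2$-Betti numbers (compare \cite{Ga}).

If $a\in\Z\mathcal R$ has size less than $\eta^2$, then $|a_nx|\leq\eta$ for large $n$ and \emph{all} $x\in\T^n$, however large the entries of $a$ are. Fix $\alpha>0$. Choose $g^\circ,\kappa^\circ\in\Z\mathcal R$ so close to $g,\kappa$ that
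\[g^\circ d'-dg^\circ\qquad\text{and}\qquad g^\circ f-1-d\kappa^\circ-\kappa^\circ d\]
have size less than $(\alpha/5)^2$. Let $L\geq1$ bound the norms of $g_n^\circ$ and $\kappa_n^\circ$, and put $\alpha'=\alpha/(5L)$.

Given $\beta'>0$, choose $f^\circ\in\Z\mathcal R$ so close to $f$ that the second bound persists with $f^\circ$ in place of $f$, and that $d'f^\circ-f^\circ d$ has size less than $(\beta'/2)^2$. For small $\beta$ and large $n$, the matrix $f_n^\circ$ maps $\beta$-cocycles in $\T^{m_p}$ to $\beta'$-cocycles. Let $x$ be a difference of two $\beta$-cocycles, and suppose that $f_n^\circ x=d'_nz+w$ with $|w|\leq\alpha'$. Then, for small $\beta$,
\[|x-d_n(g_n^\circ z-\kappa_n^\circ x)|\leq|g_n^\circ w|+|\kappa_n^\circ d_nx|+\tfrac25\alpha\leq\tfrac35\alpha+2L\beta\leq\alpha .\]
So $\alpha$-separated sets go to $\alpha'$-separated sets, and $S_p(\alpha,\beta)\leq S'_p(\alpha',\beta')$. Since $\alpha'$ does not depend on $\beta'$, we get $e_p(N)\leq e_p(N')$. The situation is symmetric.
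\end{proof}

\subsection{The entropy formula}
Theorem \ref{T2} follows from Lemma \ref{inv} and the next result, applied to both $N$ and $N'$.

\begin{proposition}\label{formula}
If $C(N)$ is $L^2$-acyclic, then it is of determinant class, the $e_p(N)$ are finite, and
\[\tau(C(N))=\sum_p(-1)^pe_p(N).\]
\end{proposition}
\begin{proof}
On each of our tori put $\gamma_t(x)=\sum_{\tilde x}e^{-\pi\|\tilde x\|^2/t}$, summing over the lifts of $x$. This function is even and has positive Fourier coefficients. We use the following inequalities, in the style of Banaszczyk \cite{Ba}:
\begin{gather}
\gamma_t(x+y)+\gamma_t(x-y)\geq2e^{-\pi n|y|^2/t}\gamma_t(x),\label{G1}\\
\gamma_t(x)\leq e^{-\pi n|x|^2/2t}\gamma_{2t}(x),\qquad\gamma_{2t}(x)\leq\gamma_{2t}(0)\leq2^{n/2}\gamma_t(0).\label{G2}
\end{gather}
The first follows termwise from $\cosh\geq1$, and the second is also termwise. The last two follow from Poisson summation.

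Write $D=d_n^p$, and let $\nu$ be the Haar probability measure of $T_p$. For $0<t\leq s$ put
\[I(t)=\int\gamma_t(Dx)\,d\nu,\qquad J(s,t)=\int\gamma_t(Dx)\frac{\gamma_s(x)}{\gamma_s(0)}\,d\nu,\qquad H(s,t)=\lim_n\frac1n\log\frac{I(t)}{J(s,t)}\geq0 .\]
We evaluate $H$ in two ways.

\emph{Step 1: determinants.} Let $W_p=(d_n\R^{m_{p-1}})^\perp$, $r_p=\dim W_p$ and $L_p=W_p\cap\Z^{m_p}$. Then $T_p=W_p/L_p^*$, where $L_p^*$ is the dual lattice. Set
\[\theta_p(t)=\sum_{l\in L_p}e^{-\pi t\|l\|^2},\qquad\psi_p(t)=t^{r_p/2}\theta_p(t).\]
Poisson summation gives $\gamma_t(0)=\operatorname{covol}(L_p)\,\psi_p(t)$ on $T_p$. Hence $\Psi_p(t)=\lim_n\frac1n\log\psi_p(t)$ is non-decreasing in $t$. Let $\Psi_p\in[-\infty,\infty)$ be its limit as $t\to0$.

Expanding $\gamma_t$ into its Fourier series gives
\begin{equation}\label{I}
I(t)=t^{m_{p+1}/2}\theta_{p+1}(t)=t^{(\rk D)/2}\psi_{p+1}(t).
\end{equation}
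Unfolding $\gamma_s$ and evaluating the Gaussian integrals over $W_p$ gives
\[J(s,t)=\frac{t^{r_p/2}}{\psi_p(s)}\,{\det}_{W_p}(t/s+D^*D)^{-1/2}\sum_{l\in\Z^{m_{p+1}}}e^{-\pi\langle(t+sDD^*)^{-1}l,l\rangle}.\]
The last sum lies between $1$ and $\big(\sum_{l\in\Z}e^{-\pi l^2/(Cs)}\big)^n$, with $C$ independent of $n$, $s$ and $t$.

The Betti number $b_p=r_p-\rk D$ is $o(n)$, because the limiting spectral measure of the Laplacian has no atom at zero. By induction on $p$, it follows that $\frac1n\rk d_n^p$ tends to the von Neumann rank of $d^p$. Hence, for fixed $u>0$,
\[\frac1n\log{\det}_{W_p}(u+D^*D)\longrightarrow\int_{0^+}^\infty\log(u+\lambda^2)\,dF_p(C(N),\lambda).\]
The product of the non-zero eigenvalues of $D^*D$ is a positive integer. So the left side is at least $\frac1nb_p\log u$, and the right side is non-negative. Letting $u\to0$ shows that $\log\det d^p\geq0$, so $C(N)$ is of determinant class. Altogether,
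\begin{equation}\label{H}
H(s,t)=\Psi_{p+1}(t)+\Psi_p(s)+\frac12\int_{0^+}^\infty\log(t/s+\lambda^2)\,dF_p(C(N),\lambda)+o(1),
\end{equation}
where the error tends to zero with $s$, uniformly in $t\leq s$. Since $H\geq0$, all $\Psi_p$ are finite.

\emph{Step 2: entropy.} Let $\mu_t$ be the probability measure $I(t)^{-1}\gamma_t(Dx)\,d\nu$, and put $\bar\gamma_s=\gamma_s/\gamma_s(0)$. Then $J/I=\int\bar\gamma_s\,d\mu_t$.

By \eqref{I}, $I(2t)\leq2^{n/2}I(t)$. With \eqref{G2} this gives $\mu_t\{|Dx|>\sqrt t\}\leq(2e^{-\pi})^{n/2}<\frac12$. Let $E$ be a maximal $\alpha$-separated set of $\sqrt t$-cocycles. For some $y\in E$, the closed $\alpha$-ball around $y$ has $\mu_t$-measure at least $1/(2|E|)$. Both $\bar\gamma_s$ and $\mu_t$ have non-negative Fourier coefficients, and $\bar\gamma_s(z)\geq e^{-\pi n|z|^2/s}$ by \eqref{G1}. Therefore
\[\int\bar\gamma_s\,d\mu_t\geq\int\bar\gamma_s(x-y)\,d\mu_t(x)\geq\frac{e^{-\pi n\alpha^2/s}}{2|E|}.\]
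Thus $H(s,t)\leq S_p(\alpha,\sqrt t)+\pi\alpha^2/s$. Letting $t\to0$ and then $\alpha\to0$ gives
\begin{equation}\label{upper}
\limsup_{t\to0}H(s,t)\leq e_p(N).
\end{equation}

Conversely, let $E$ be an $\alpha$-separated set of $\beta$-cocycles, and let $B=\{|x|\leq\alpha/2\}$. The sets $y+B$, $y\in E$, are disjoint. By \eqref{G1} and the symmetry of $B$, each has $\mu_t$-measure at least $e^{-\pi n\beta^2/t}\mu_t(B)$. So $\mu_t(B)\leq e^{\pi n\beta^2/t}/|E|$. Outside $B$, \eqref{G2} gives $\bar\gamma_s\leq2^{n/2}e^{-\pi n\alpha^2/8s}$. Hence
\[H(s,t)\geq\min\Big\{S_p(\alpha,\beta)-\frac{\pi\beta^2}t,\ \frac{\pi\alpha^2}{8s}-\frac{\log2}2\Big\}.\]
Let $\beta$, $t$, $s$ and $\alpha$ tend to zero, in this order. Together with \eqref{H} and \eqref{upper} we obtain
\[e_p(N)=\Psi_p+\Psi_{p+1}+\log\det d^p .\]
This holds for all $p\in\Z$, and $\Psi_p=0$ for all but finitely many $p$. The $\Psi_p$ therefore cancel in the alternating sum.
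\end{proof}

\section{Comparison with analytic torsion}\label{analytic}

We prove Theorem \ref{T3} by approximating two copies of $M$ by closed manifolds. Constants are called \emph{uniform} if they depend only on $\eps$ and on the bounds for the geometry, for $h$ and for the net.

\subsection{A uniform de Rham theorem}
The following is a version of Dodziuk's theorem \cite{Do}. It does not require $X$ to be simply connected. Let $\iota\colon|N(P)|\to X$ be the centre of mass map, and let $I$ be integration of $\iota^*\alpha$ over simplices.

\begin{lemma}\label{derham}
The map $I\colon L^2(\Omega)\otimes\DR_1\to C(N(P))$ is a homotopy equivalence. It, a homotopy inverse and the homotopies have uniformly bounded norms.
\end{lemma}
\begin{proof}
Normalized bump functions around the points of $P$ give a map $\phi\colon X\to|N(P)|$ with uniformly bounded derivatives. Let $W$ send a cochain to the $\phi$-pullback of its Whitney form. It is bounded from $\ell^2$ to every Sobolev space. Elliptic estimates give
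\[\sum_{x\in P_\omega}\sup_{B(x,1)}|\alpha|^2\leq C\|(1+\Delta)^{\dim X}\alpha\|^2 .\]
So $I$ is bounded on $\DR_1$, as is every operator of bounded propagation which is bounded for local supremum norms. Let $\Pi$ be the projection onto $\DR_1$. We show that $\Pi W$ is a homotopy inverse of $I$.

Dupont's homotopy \cite{Du} on the simplices joins $WI$ to $\phi^*\iota^*$. The short geodesics from $\iota\phi(x)$ to $x$ give a homotopy from $\phi^*\iota^*$ to the identity. Both are bounded for local supremum norms. Applying $\Pi$ gives $\Pi WI\simeq1$.

Next, $1-\Pi=dG+Gd$ with $G=d^*\Delta^{-1}(1-\Pi)$, which is bounded and commutes with $\Delta$. So $I\Pi W\simeq IW$. The transpose of the scalar operator $IW$ is a real chain map which preserves the augmentation, has bounded entries and has propagation $O(\eps)$. Balls of radius $O(\eps)$ are contractible. Hence reduced cycles of the nerve in such a ball bound in the ball whose radius is larger by $2\eps$. Only finitely many subcomplexes occur, so there are uniformly bounded linear filling maps. Induction on dimension, as in Lemma \ref{steps}, gives $IW\simeq1$.
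\end{proof}

By (H3), this proves the first assertion of Theorem \ref{T3}. From now on we assume that $\DR(X)$ and $C(N(P))$ are admissible.

\subsection{Chopping and doubling}
We need a form of the Cheeger--Gromov chopping theorem \cite{CG,CG2}. The proof uses successive perturbations as in \cite{Don}.

\begin{lemma}\label{chop}
There are smooth functions $f_j$ on $M$ such that $M_j=\{f_j\leq0\}$ is compact and contains the $j$-ball around a base point, the derivatives of $f_j$ of each positive order are bounded independently of $j$, and $|f_j|+|\nabla f_j|\geq\eta$ for some $\eta>0$ independent of $j$.
\end{lemma}
\begin{proof}
In case (ii) take $f_j=r-R_j$ with $R_j$ large. In general, convolution on $X$ with a normalized bump kernel turns bounded functions on $M$ into functions with uniformly bounded derivatives. Choose a maximal $1$-separated set $\{z_i\}\subset M$. By volume comparison, it splits into a bounded number of $10$-separated classes. Smoothing gives functions $\beta_i$ equal to $1$ on $B(z_i,2)$ and supported in $B(z_i,4)$. It also gives a function $f$ with $|f|\leq1$, equal to $-1$ on the $j$-ball and to $1$ outside a compact set.

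Given $a>0$ and bounds for $f$ and its derivatives, there is $\eta>0$ with the following property: for each $i$, some $|t_i|\leq a$ satisfies $|f+t_i|+|\nabla f|\geq\eta$ on $B(z_i,1)$. Otherwise, lift to $X$ and pass to a smooth limit in a fixed number of normal charts. The limit function would have no regular value in $[-a,a]$, contradicting Sard's theorem.

Add $t_i\beta_i$ to $f$ for all $i$ in the first class, then repeat with the second class, and so on. At each stage take $a$ so small that the earlier inequalities survive with half their constants, and that $f$ changes by less than $1/2$ in total.
\end{proof}

The gradient flow of $f_j$ gives a collar of $\partial M_j$ of uniform width, with uniformly bounded derivatives. Inside it, use a cut-off to make the Riemannian metric a product near the boundary. Replace $h$ by its pullback under a smooth map which retracts a smaller collar to the boundary and is the identity outside the collar. This keeps $h$ unimodular. Doubling yields closed oriented manifolds with $\Gamma$-coverings $Y_j$ of uniformly bounded geometry. The modified regions leave every compact subset of $M$, so their volumes tend to zero.

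The complex $\DR(Y_j)$ is of determinant class. In case (i) this follows from \cite{ES} and Theorem \ref{closed}. In case (ii), the Hodge star shows that $\DR(X)$ is also admissible for the contragredient representation $\rho^*$. By Lemma \ref{derham} and Theorem \ref{T1}, the cellular complexes of $M_j\simeq M$ are admissible for both $\rho$ and $\rho^*$. By Poincar\'e duality, the complex of $(M_j,\partial M_j)$ is admissible for $\rho$. So is the complex of the double, by (H1).

Define a net $P_j$ on $Y_j$ as follows. Use the points of $P$ in both copies of the unmodified region. Add those points of a net for $Y_j$, as constructed in Section \ref{nets}, which lie within $\eps$ of the modified region. The bounds are uniform in $j$. Put $C_j=C(N(P_j))$.

For fixed $t,T>0$, the heat traces and the quantities \eqref{tauT} satisfy
\begin{equation}\label{conv}
\begin{aligned}
\tau_T(\DR(Y_j))&\to2\tau_T(\DR(X)),&\qquad\tr e^{-t\Delta_p[Y_j]}&\to2\tr e^{-t\Delta_p[X]},\\
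\tau_T(C_j)&\to2\tau_T(C(N(P))),&\tr e^{-t\Delta_p[C_j]}&\to2\tr e^{-t\Delta_p[C(N(P))]}.
\end{aligned}
\end{equation}
For the second line, note that traces of polynomials in the Laplacians are local and that the Laplacians are uniformly bounded. So the spectral measures converge weakly, and each quantity is the integral of a continuous function.

For the first line we use two standard facts about bounded geometry \cite{CGT,Ro}. The heat kernel on the diagonal has a small time expansion with bounded local coefficients and a uniform remainder $O(t^{1/2})$ on $(0,T]$. For fixed $t$, its values at two points with isometric $\varrho$-neighbourhoods differ by an amount tending to zero as $\varrho\to\infty$. Hence the densities of both quantities are uniformly bounded and converge pointwise on each copy of $M$. Dominated convergence applies because $\Vol(M)<\infty$.

\subsection{Proof of Theorem \ref{T3}}
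The formula of Theorem \ref{closed} holds on $Y_j$ with $N(P_j)$ in place of a triangulation. Indeed, pass from the triangulation to the nerve of a deterministic net $Q$ by (W), and then to $P_j\sqcup Q$ and $P_j$ by Lemma \ref{change}. These equivalences have null cones. They are compatible with the maps to $Y_j$ up to equivariant homotopy, hence with $I$ on cohomology, so (H2) applies. By Lemma \ref{derham}, $H^p(I)$ and its inverse are uniformly bounded. Therefore
\begin{equation}\label{betti}
|\tau(\DR(Y_j))-\tau(C_j)|\leq C\sum_pb_p^{(2)}(C_j).
\end{equation}

Let $\vartheta_p(t)=\int_{0^+}^\infty e^{-t\lambda^2}dF_p(\lambda)$ for $\DR(Y_j)$, and let $\vartheta'_p$ be the same function for $C_j$. The two complexes have equal $L^2$-Betti numbers, so the contributions of the kernels cancel, and
\begin{equation}\label{split}
\tau(\DR(Y_j))-\tau(C_j)=\tau_T(\DR(Y_j))-\tau_T(C_j)-\frac12\sum_p(-1)^p\int_T^\infty(\vartheta_p-\vartheta'_p)\frac{dt}t .
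\end{equation}
By Lemma \ref{derham} and (H3), there is a uniform $L>1$ such that each of the two spectral density functions at $\lambda\leq1/L$ is bounded by the other at $L\lambda$. The heat traces at time one are bounded independently of $j$. Integration by parts therefore gives $\vartheta_p(t)\leq\vartheta'_p(t/L^2)+Ce^{-ct}$ for $t\geq2$, with $C,c>0$ independent of $j$. Hence, for $T\geq2$,
\[\int_T^\infty(\vartheta_p-\vartheta'_p)\frac{dt}t\leq\int_{T/L^2}^T\vartheta'_p\,\frac{dt}t+C'e^{-cT}\leq2\log L\cdot\vartheta'_p(T/L^2)+C'e^{-cT}.\]
The same holds with $\vartheta_p$ and $\vartheta'_p$ exchanged.

Let $E_j(t)$ be the sum of all heat traces of $\DR(Y_j)$ and $C_j$, kernels included. It dominates $\vartheta_p(t)$, $\vartheta'_p(t)$ and the $L^2$-Betti numbers. By \eqref{betti} and \eqref{split},
\[|\tau_T(\DR(Y_j))-\tau_T(C_j)|\leq C\big(E_j(T/L^2)+e^{-cT}\big).\]
Letting $j\to\infty$ and using \eqref{conv}, we obtain the same inequality for $\DR(X)$ and $C(N(P))$. Both are $L^2$-acyclic, so their heat traces tend to zero at large times. Letting $T\to\infty$ gives $\log\TAn(M,\rho)=\tau(C(N(P)))$. \qed

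\end{document}
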